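\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\def\C{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\OO}{\mathscr O}
\newcommand{\F}{\mathcal F}
\def\U{\mathrm U}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\I}{\mathrm I}
\newcommand{\sE}{\mathsf E}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Kodaira dimension of ball quotients]{The Kodaira dimension of ball quotients:\\ the optimal dimension bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

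\begin{abstract}
We prove that every non-compact arithmetic quotient of the complex ball of dimension $n\ge14$ is of general type. This includes the quotient by the full unitary group of any Hermitian lattice of signature $(1,n)$ over any imaginary quadratic field. The bound $14$ is optimal. In particular, the finite exceptional set in a theorem of Horinaga, Maeda and Yamauchi is empty, and their hypotheses on the parity of $n$ and on the discriminant can be removed. The critical lattices are treated by means of nef and effective divisors constructed from theta functions.
\end{abstract}

\maketitle

\section{Main results}

A modular variety becomes of general type when its group is made small enough \cite{AMRT}. At full level one expects the same conclusion once the dimension is large. For Siegel modular varieties this goes back to Tai \cite{Tai}, and for orthogonal ones it is due to Gritsenko, Hulek and Sankaran \cite{GHS07,GHS08} and to Ma \cite{Ma}. In this paper we find the exact dimension from which it holds for non-compact arithmetic ball quotients.

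Let $E$ be an imaginary quadratic field of discriminant $-D$, with ring of integers $\OO$. Let $(L,h)$ be a Hermitian $\OO$-lattice of signature $(1,n)$, and put $V=L\otimes_\OO E$. The group $\Gamma_L=\U(L,h)$ acts on the ball $\B^n$ of $h$-positive lines in $V_\C=V\otimes_E\C$, and we write $\F_L=\Gamma_L\backslash\B^n$.

Horinaga, Maeda and Yamauchi \cite[Theorem 1.1]{HMY} studied $\F_L$ for even $n>12$ and odd $D>3$. They showed that it is of general type with finitely many exceptions, and without exception if $n>207$ or $D>2557$. We prove the following.

\begin{thm}\label{main}
\leavevmode
\begin{enumerate}
\item \textup{(General type)} If $n\ge14$, then $\F_L$ is of general type for every $E$ and every $L$.
\item \textup{(Optimality)} If $E=\Q(\sqrt{-3})$ and $L$ is unimodular of signature $(1,13)$, then $\F_L$ is uniruled.
\end{enumerate}
\end{thm}

The group $\Gamma_L$ need not be a maximal discrete group of automorphisms of the ball. The same bound holds for the larger groups.

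\begin{thm}\label{main2}
Let $n\ge14$. Then $\Gamma\backslash\B^n$ is of general type for every non-cocompact arithmetic lattice $\Gamma\subset\mathrm{PU}(1,n)$.
\end{thm}

We do not treat cocompact lattices, and we do not classify the exceptions with $n\le13$.

For torsion-free groups, general type was proved by Bakker and Tsimerman \cite{BT} by differential-geometric methods. The proof in \cite{HMY} combines a cusp form of weight $n$, obtained from Arthur's multiplicity formula, with Maeda's estimate of the branch divisor \cite{Mae24} and Behrens's theorem on canonical singularities \cite{Beh}. Horinaga and Maeda \cite{HM1} refined the last ingredient and extended the finiteness statement to some smaller even $n$, still for odd $D>3$. For $D=3$, Watson found non-canonical singularities in arbitrarily large dimension; see the account in \cite{HM1}.

We use neither Arthur's formula nor canonical singularities. All obstructions are written as vanishing conditions and counted together, in the manner of \cite{Tai,GHS08,Mae24}. This leaves a short list of lattices over $\Q(\sqrt{-3})$ and $\Q(\sqrt{-1})$. For some of them the count gives several times more conditions than modular forms. The main new ingredient, which handles these lattices, is a pair of positivity theorems derived from theta functions (Theorems \ref{thm:nef} and \ref{thm:eff}). By contrast, Theorem \ref{main}(2) is a direct application of the Miyaoka--Mori criterion, used as in \cite{GH,Mae20,BBFW}.

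\section{Strategy of the proof}

\subsection{Obstruction spaces}
Put $k=n+1$ and $(\,,\,)=-h$. The \emph{norm} of $v$ is $(v,v)$, so mirrors are orthogonal to vectors of positive norm. Let $L^*$ be the dual lattice, and write $\det L=[L^*:L]^{1/2}=\prod_pp^{t_p}$. We call $L$ \emph{reduced} if
\begin{itemize}
\item $L_p=L_p^*$ for split $p$;
\item $\pi L_p^*\subset L_p\subset L_p^*$ and $t_p\le k/2$ for nonsplit $p$, where $\pi$ is a uniformizer of $E_p$.
\end{itemize}
After scaling the form, every arithmetic subgroup of $\U(V)$ preserves a reduced lattice. Indeed, take a maximal invariant integral lattice. It is self-dual at split primes. If $L_p^*/L_p$ had exponent $\pi^j$ with $j\ge2$, we could add $\pi^{j-1}L_p^*$ to it. If $t_p>k/2$, then $p$ is inert, and we replace $L_p$ by $L_p^*$ and multiply the form by $p$.

Let $L$ be reduced. Let $M$ be the lattice equal to $L^*$ at ramified primes and to $L$ elsewhere. Its norms are integers. An element $g\in\U(V)$ has \emph{type} $\frac1\ell(a_1,\dots,a_r)$, where $0<a_i<\ell$, if it has the eigenvalues $e^{2\pi ia_i/\ell}$ on a positive definite subspace $W_g$ and is trivial on $W_g^\perp$.

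An isotropic vector $\rho\in V$ gives a cusp and the translations $T_s=1+is(\cdot,\rho)\rho$. Let $s_0>0$ be minimal with $T_{s_0}\in\Gamma_L$. Orders of vanishing at the cusp are measured in the Fourier--Jacobi parameter of period $s_0$. Put $\nu=1$ if $D=3$ and $M\cap E\rho\not\subset L$, and $\nu=2$ otherwise.

Let $m\ge1$, and let $f$ be a modular form for a subgroup of finite index in $\Gamma_L$. We consider three conditions.
\begin{enumerate}
\item[(A)] (Cusp obstruction) $f$ has order at least $\nu m$ at every cusp.
\item[(B)] (Reflective obstruction) $f$ has order at least $(\ell-1)m$ along the mirror of every reflection of order $\ell$ in $\Gamma_L$.
\item[(C)] (Elliptic obstruction) $f$ has multiplicity at least $(\ell-\sum a_i)m$ along the ball of $W_g^\perp$ whenever $g\in\Gamma_L$ has type $\frac1{12}(1,5)$, $\frac18(1,3)$, or $\frac1\ell(1,\dots,1)$ with $2\le r<\ell$.
\end{enumerate}

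\begin{thm}\label{thm:criterion}
Let $n\ge14$ and let $\Gamma\subset\GU(V)/E^\times$ be arithmetic. Let $\Gamma^1$ be the arithmetic group of all $g\in\U(V)$ with $\det g\in\OO^\times$ and image in $\Gamma$, and let $L$ be a reduced lattice preserved by $\Gamma^1$. If a nonzero form of weight less than $km$ satisfies \textup{(A)}, \textup{(B)} and \textup{(C)}, then $\Gamma\backslash\B^n$ is of general type.
\end{thm}

\subsection{Estimation of the obstruction spaces}\label{sub:cost}
We work on $Y=\Gamma'\backslash\B^n$ for a sufficiently small neat group $\Gamma'$. Let $\lambda$ be the bundle of modular forms of weight one, and let $\overline Y=Y\sqcup\Delta$ be the toroidal compactification. We call a $\Q$-divisor $A$ on $Y$ \emph{nef} if it extends to a nef $\R$-divisor on $\overline Y$. We call it \emph{pseudo-effective} if $A+\epsilon\lambda$ is $\Q$-effective for all rational $\epsilon>0$. Nef divisors are pseudo-effective.

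The \emph{cost} of a set of conditions in weight $a$ is the upper limit, over sufficiently divisible $m$, of their codimension in $M_{am}(\Gamma')$ divided by $\dim M_{am}(\Gamma')$. Costs are subadditive. Suppose that $(k-a)\lambda-F$ is pseudo-effective for an effective $\Q$-divisor $F$. Then the form required in Theorem \ref{thm:criterion} exists provided that
\begin{equation}\label{goal}
\text{(A), (B), (C), with the orders in (B) lowered by $mF$, cost less than $1$ in weight $a$.}
\end{equation}
Indeed, all our bounds are continuous in $a$. So we may solve these conditions in weight $(a-2\epsilon)m$ and multiply by a section of $m((k-a+\epsilon)\lambda-F)$.

For most lattices we take $a=k$ and $F=0$. For the others we need the next two theorems. When $D\in\{3,4\}$, let $H_1,H_2,H_3$ be the reduced divisors formed by the hyperplanes $r^\perp$ with
\[
H_1:\ r\in L,\ (r,r)=1;\qquad H_2:\ r\in L,\ (r,r)=2,\ (r,L)=\OO;\qquad H_3:\ r\in M,\ (r,r)=1 .
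\]
Write $\I_{n,1}=\langle1\rangle^n\oplus\langle-1\rangle$.

\begin{thm}\label{thm:nef}
Let $D=3$ and $L=\I_{n,1}$. For $k=15,16,17$ respectively, the divisors
\[
N_{15}=9\lambda-H_2-6H_1,\qquad N_{16}=9\lambda-H_2,\qquad N_{17}=15\lambda-H_2+6H_1
\]
are nef.
\end{thm}

\begin{thm}\label{thm:eff}
Let $D=3$ and $k=15$. Then $75\lambda-13H_3$ is $\Q$-effective for every reduced $L$.
\end{thm}

\subsection{Organization of the paper}
Theorem \ref{thm:criterion} is proved in Section \ref{sec:ext}. Section \ref{sec:vol} collects facts on volumes and degrees, and Section \ref{sec:cost} bounds the three costs. Section \ref{sec:theta} proves Theorems \ref{thm:nef} and \ref{thm:eff}. Section \ref{sec:special} sharpens the reflective estimate for a few lattices, and Section \ref{sec:end} assembles the cases.

\section*{Notation and conventions}
We assume $k\ge15$ unless the contrary is said. Let $w=\#\OO^\times$, let $h_E$ be the class number and $\chi$ the quadratic character of $E$, and put $d=\prod_{p\nmid D}p^{t_p}$. Put $\Lambda^\vee=(\sqrt{-D})^{-1}\Lambda^*$ for a lattice $\Lambda$. We write $\varphi$ for Euler's function and $x_+=\max(x,0)$, and we set
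\[
c=\frac{2\pi}{\sqrt D},\qquad u_k=\frac{c^k}{w\,(k-1)!},\qquad \phi(x)=(1+x)^n-1 .
\]
The numerical inequalities below are evaluations of closed formulas. The rounded values of $2^{k-1}u_k$ are as follows.
\[
\begin{array}{c|ccccccc}
k&13&14&15&16&17&18&19\\\hline
D=3&26.8486&14.9840&7.76514&3.75584&1.70309&0.72684&0.29296\\
D=4&&3.00018&1.34648&0.56401&0.22149&&
\end{array}
\]

For $D=3$ put $\theta=\sqrt{-3}$, $\omega=e^{2\pi i/3}$, $t=t_3$ and $\sigma=3^{-t}+3^{-7}$, and let $d_0$ be the squarefree part of $d$. Let $\II_{13,1}$ be the sum of the complex Leech lattice and a hyperbolic plane $\II_{1,1}$, both scaled so that $\Lambda^\vee=\Lambda$. By the local classification and strong approximation \cite{Shi}, every maximal integral lattice in $V$ is isometric to $\I_{n-1,1}\oplus\langle d_0\rangle$. For $k=15$, every lattice maximal among those with integral norms is isometric to $\II_{13,1}\oplus\langle d_0\rangle$.

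\section{Extension of pluricanonical forms}\label{sec:ext}

\subsection{Elements of age less than one}
The age of an automorphism with tangent eigenvalues $e^{2\pi ix_j}$, $0\le x_j<1$, is the sum of the exponents $x_j$. The next lemma follows the cyclotomic analysis of \cite{Beh,HM1}. The two finite checks in its proof are also tabulated in \cite{HM1}. For the use of the adjoint representation, compare \cite{HM2}.

\begin{lem}\label{lem:age}
Let $g\in\GU(V)$ act on $\B^n$ with finite order and have age less than $1$ at a fixed point $z$. Then its eigenvalue $\alpha$ on the line $z$ lies in $E$. The exponents of $\alpha^{-1}g$ are multiples of $1/w$, apart from at most one of the pairs
\[
\tfrac1{12}(1,7)\ \ (D=3),\qquad \tfrac18(1,5),\ \tfrac1{12}(1,5)\ \ (D=4),\qquad \tfrac18(1,3)\ \ (D=8).
\]
\end{lem}

\begin{proof}
An eigenvalue $\beta$ contributes the exponent of $\beta/\alpha$ to the age. The distance from $x$ to $\Z$ satisfies
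\begin{equation}\label{cos}
\|x\|\ge(1-\cos2\pi x)/4.56 .
\end{equation}
Hence the mean of $\|j/\ell\|$ over $j\in(\Z/\ell)^\times$ exceeds $2/15$ for all $\ell\ge2$. This is checked directly if $\varphi(\ell)\le2$, and follows from \eqref{cos} otherwise.

Consider a Galois orbit over $E$ of $b\ge2$ eigenvalues, contributing $x_1,\dots,x_b$. The ratios of its distinct members form a multiset stable under $\mathrm{Gal}(\overline\Q/\Q)$. So
\[
2(b-1)\sum x_i\ge\sum_{i\ne j}\|x_i-x_j\|\ge\tfrac2{15}\,b(b-1),
\]
and the orbit contributes at least $b/15$. Therefore some eigenvalue lies in $E$, and after scaling all eigenvalues are roots of unity.

An orbit of order $\ell$ with $D\nmid\ell$ has $\varphi(\ell)$ members, whose sum has absolute value at most $1$. By \eqref{cos}, $\varphi(\ell)\le4$. If $D\mid\ell$, the two numbers are $\varphi(\ell)/2$ and $\frac12\sqrt{D+1}$. Then $\varphi(\ell)<9.12+\sqrt{D+1}$, which forces $\varphi(\ell)\le10$.

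Suppose $\alpha\notin E$. After multiplying by a unit, $w$ divides the order $\ell$ of $\alpha$. Each eigenvalue in $E$ then contributes at least $1/\ell$, so $\ell>15$. Thus $D\mid\ell$ and $\ell\in\{16,18,20,22,24,30\}$. By inspection the orbit of $\alpha$ contributes at least $11/15$. There are at least ten other eigenvalues, and they contribute at least $10/30$. This is a contradiction.

So we may take $\alpha=1$. An orbit of size at least two with $D\nmid\ell$ is closed under inversion and contributes at least $1$. Adding up the exponents for the pairs $D\mid\ell$ with $4\le\varphi(\ell)\le10$ leaves the four orbits listed.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}
Take $\Gamma'$ normal in $\Gamma$ and put $G=\Gamma/\Gamma'$. Let $v$ be a divisorial valuation of $\C(Y)$ with inertia group $\langle g\rangle\subset G$ of order $\ell$, where $g$ multiplies a uniformizer by $e^{2\pi i/\ell}$. At a point of the centre of $v$ on $\overline Y$, take eigencoordinates $z_j$ with exponents $x_j$. Then $v(z_j)\ge\ell x_j$, and the log discrepancy of $v$ is at least $\sum v(z_j)$. Let $v_g$ be the order of vanishing with weights $x_j$. As in \cite{Tai}, an invariant form $\psi\,(dz)^m$ is therefore regular at the corresponding divisor over $\overline Y/G$ if
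\begin{equation}\label{RT}
v_g(\psi)\ge m\Bigl(1-\sum x_j\Bigr).
\end{equation}

It suffices to verify these inequalities for the local expression of $f$, treated as if it had weight $km$. Indeed, they are permuted by $G$. After passing to a power, $f$ has weight $km'$ with $m'<m$. Put $f_1=\prod_{g\in G}g^*f$. The product of $f_1^l$ with any $\Gamma$-invariant form of weight $kl|G|(m-m')$ is then a regular pluricanonical form, which gives general type.

\emph{Interior points.} We may assume $\age g<1$. By Lemma \ref{lem:age}, $g$ lifts to an element of $\Gamma^1\subset\Gamma_L$ with $\alpha=1$. For reflections and for the types in (C), \eqref{RT} follows from (B) and (C).

For the types $\frac16(1,\dots,1,2,\dots,2)$ and $\frac1{12}(1,5,3)$, the relevant factors of the minimal polynomial have unit resultant. So the part of type $\frac16(1,\dots,1)$ or $\frac1{12}(1,5)$ acts on an orthogonal summand of $L$ and lies in $\Gamma_L$. Its inequality implies that of $g$. The remaining types are
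\[
\tfrac16(1,3),\ \tfrac16(1,1,3),\ \tfrac1{12}(1,7),\ \tfrac1{12}(1,7,2),\ \tfrac14(1,2),\ \tfrac18(1,5);\qquad \tfrac16(2,3),\ \tfrac16(1,4).
\]
Use $g^2$ for the first six and $g^3$ for the last two. The cases already treated show that $f$ has multiplicity at least $2m,m,4m,4m,m,2m,m,m$ respectively along the fixed locus. This gives \eqref{RT}.

\emph{Boundary points} (compare \cite{Beh,Mae21}). Here $g$ lifts to an element of $\Gamma^1$ fixing $\rho$, with Jordan decomposition $g=g_0T_s$ and $g_0$ of finite order. Let $T_{s'}$ generate the translations in $\Gamma'$. In Siegel coordinates adapted to $g_0$, the element $g$ multiplies the boundary parameter $q$ by $e^{2\pi is/s'}$ and acts through $g_0$ on the other coordinates. As $v(q)>0$, we may give $q$ the weight $s/s'\in(0,1]$. Since $\psi=f/q^m$, we need
\[
v_g(f)\ge m(1-\age g_0).
\]
If $1\ne g_0\in\Gamma_L$, this follows from the interior case. In general, let $\epsilon\ge1$ be the least integer with $T_{\epsilon s}\in\Gamma_L$. Then (A) gives $v_g(f)\ge\nu m/\epsilon$, so it is enough that $\epsilon(1-\age g_0)\le\nu$. This is clear if $g_0=1$ or $\age g_0\ge1$.

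Otherwise let $Q$ be the minimal polynomial of $g_0$ on $W_{g_0}$. The operator $(g-1)Q(g)=Q(1)(T_s-1)$ preserves $L$. So $\epsilon$ divides every rational integer in $Q(1)\OO$. Going through the types, we find $\epsilon(1-\age g_0)\le2$. For $D=3$ we even find $\epsilon(1-\age g_0)\le1$, unless $Q(1)\OO=\theta\OO$. In that case let $\rho$ generate $M\cap E\rho$, and suppose $\rho\notin L$. Then $is$ is integral at $3$. Being purely imaginary, it is divisible by $\theta$ there. Hence $T_s$ and $g_0$ lie in $\Gamma_L$. \qed

\section{Volumes and degrees}\label{sec:vol}

\subsection{Volumes}
The boundary $\Delta$ is a disjoint union of abelian varieties $\Delta_i$ with negative normal bundles, and $\lambda$ is nef, big and trivial on $\Delta$. For a cycle $Z$ of dimension $j\ge1$ and a $\Q$-divisor $A$ on $Y$, put
\[
\deg Z=\frac{Z\cdot\lambda^j}{\lambda^n},\qquad \vol(A)=\lim_m\frac{n!\,h^0(Y,mA)}{m^n\lambda^n}.
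\]
Up to the factor $\lambda^n$, this is the usual volume of an extension of $A$ with large boundary coefficients. Restriction to a sub-ball quotient means pull-back to its normalization, where $\deg$ and $\vol$ are normalized in the same way. A hyperplane containing the sub-ball restricts to $-\lambda$.

\begin{lem}\label{lem:vol}
We have $\vol(A)\le(\deg A)_+^n$. If $F=\sum F_i$ is a reduced divisor formed by hyperplanes, then
\begin{equation}\label{slice}
\vol(A)-\vol(A-\mu F)\le n\sum_i\deg F_i\int_0^\mu\vol\bigl((A-sF)|_{F_i}\bigr)\,ds .
\end{equation}
If $\deg(A|_{F_i})\le\alpha$ and $\deg(F|_{F_i})\ge\gamma$ for all $i$, where $\alpha\ge0$ and $\gamma\neq0$, the right side is at most
\begin{equation}\label{second}
\frac{\deg F}\gamma\bigl(\alpha^n-(\alpha-\mu\gamma)_+^n\bigr).
\end{equation}
One may always take $\gamma=-1$.
\end{lem}

\begin{proof}
The first claim is the Khovanskii--Teissier inequality combined with Fujita approximation \cite[1.6, 11.4]{Laz}. The derivative of the volume along a prime divisor is $n$ times a restricted volume \cite{LM}, which gives \eqref{slice}. Applying the first claim on $F_i$ gives \eqref{second}.
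\end{proof}

The Taylor coefficients of order $j$ along a sub-ball are modular forms of weight $am+j$, once those of lower order vanish. So multiplicity $\mu m$ along a union $Z$ of sub-balls of codimension $r$ costs at most
\begin{equation}\label{first}
\deg Z\cdot r\binom nr\int_0^{\mu/a}x^{r-1}(1+x)^{n-r}dx\le\deg Z\cdot\binom nr\Bigl(\frac\mu a\Bigr)^r\Bigl(1+\frac\mu a\Bigr)^{n-r}.
\end{equation}
For $r=1$ the left side is $\deg Z\cdot\phi(\mu/a)$. For $a=k$ the right side is at most $\deg Z\cdot\mu^re^\mu/r!$.

\begin{lem}\label{lem:nef}
Suppose that $c_1(A)\in H^2(Y,\R)$ contains a smooth semipositive $(1,1)$-form $\beta$. Then $A$ is nef. Moreover, the boundary coefficients of any nef extension $\overline A$ can be increased so that it stays nef and $\overline A^{\,n-1}\Delta_i=0$ for all $i$.
\end{lem}

\begin{proof}
Let $p$ be a finite map from the Baily--Borel compactification to $\mathbb P^n$. The closed positive current $p_*\beta$ extends across the finitely many images of the cusps, and $\beta\le p^*p_*\beta$. So $\beta$ has finite mass on $\overline Y$, and its extension by zero is closed by the Skoda--El Mir theorem. By the Gysin sequence, the class of this current is that of an extension $\overline A$. Its Lelong numbers vanish on $Y$ and at a general point of each $\Delta_i$. By Demailly's regularization \cite{Dem}, $\overline A$ is nonnegative on curves meeting $Y$ and pseudo-effective on each $\Delta_i$. Since $\Delta_i$ is abelian, $\overline A$ is nef.

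Finally, add the largest multiple of $\Delta_i$ that keeps the restriction to $\Delta_i$ nef. This restriction is then not ample, so its top self-intersection is zero.
\end{proof}

\subsection{Siegel's formula}
We use the Siegel--Weil formula \cite{Weil} in three forms. Let $x(v,z)$ be the absolute value of the norm of the projection of $v$ to $z\in\B^n$. Let $m\ge0$ be rational and let $\prod\Omega_p\subset V\otimes\mathbb A_f$ be compact open. The mean over $Y$ of the number of nonzero $v\in V\cap\prod\Omega_p$ with $(v,v)=m$ and $x(v,z)\le X$ is
\begin{equation}\label{siegel}
\frac{w\,u_k}{\det L}\bigl((m+X)^n-m^n\bigr)\prod_p\delta_p .
\end{equation}
Here $\delta_p$ is the density at $m$ of the norm on $\Omega_p$, with $L_p$ and $\Z_p$ of measure one. For $m>0$, the degree of the divisor $\sum v^\perp$ is given by \eqref{siegel} with the bracket replaced by $m^n$.

In particular, let $\Lambda$ have signature $(l-1,1)$ and integral norms. Let $\gamma\in\Lambda^\vee$ and $0<m\equiv(\gamma,\gamma)\bmod\Z$. Bounding the Gauss sums in the singular series, we get
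\begin{equation}\label{coset}
\frac1w\deg\sum_{v\in\gamma+\Lambda,\ (v,v)=m}v^\perp=\frac{u_l\,m^{l-1}}{\det\Lambda}\,\mathfrak S,\qquad
|\mathfrak S-1|\le\sum_{b\ge2}\varphi(b)\,[\Lambda:\Lambda\cap b\Lambda^\vee]^{-1/2}.
\end{equation}
The same bound holds for each $\delta_p$, with $b$ a power of $p$. If $D=4$, $\gamma\in\Lambda^*$, and $\Lambda$ is integral and \emph{odd} (it has a vector of odd norm), the Gauss sum for $b=2$ vanishes.

To restrict a divisor to a sub-ball $A^\perp$, we sort its vectors by their inner products with $A$ and apply \eqref{coset} to their projections. If $A\subset\Lambda^*$ is primitive, then $\det(A^\perp\cap\Lambda)=\det A\det\Lambda$. Sometimes we omit vectors whose projections are divisible by a fixed prime in the dual lattice. These are multiples of shorter vectors, and \eqref{coset} bounds them too. Including such omissions, the relative error in replacing $\mathfrak S$ by $1$ is less than $0.002$ throughout Sections \ref{sec:special} and \ref{sec:end}. It is less than $0.001$ in Propositions \ref{prop:boot} and \ref{prop:last}.

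Finally, let $r\le5$, and write $L_W=W\cap L$. Let $\mathcal S_p$ be $\U(L_p)$-stable compact open sets of nondegenerate $r$-dimensional subspaces of $V_p$, consisting for almost all $p$ of those with $L_W$ unimodular. The sub-balls $W^\perp$ with all $W_p\in\mathcal S_p$ have total degree at most
\begin{equation}\label{grass}
B_r\prod_p\mu_p,\qquad B_r=2\prod_{i=0}^{r-1}\frac{i!\,c^{\,n-2i}}{(n-i)!},\qquad \mu_p=p^{-rt_p}\int_{\mathcal S_p}|\det L_W|_p^{-k}\,dW .
\end{equation}
Here $dW$ is the measure on the Grassmannian of $L_p$ that gives mass one to each standard affine chart over $\OO_p$. For one genus of $L_W$, this is Siegel's formula for primitive embeddings multiplied by the mass of the genus. Summing over all collections of local classes gives the inequality.

\section{The three obstructions}\label{sec:cost}
Put
\[
P=\prod_{p\nmid Dd}\bigl(1+p^{1-k}\bigr)\prod_{p\mid d}\bigl(p^{-t_p}+p^{1-k}+\tfrac32p^{t_p-k}\bigr).
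\]
Let $P'$ be the sum of those terms of the expanded product that involve some $\frac32p^{t_p-k}$. Then $P\le1.004/\min(d,12)$, and $P'\le2^{1-k}d$ if $d\le11$.

\subsection{Reflective obstructions}
For $D=3$ define
\[
\Phi(a;\mu_1,\mu_2,\mu_3)=u_k\bigl(\sigma\,\phi(\mu_1/a)+2^n\sigma\,\phi(\mu_2/a)+1.001\cdot3^t\phi(\mu_3/a)\bigr).
\]

\begin{prop}\label{prop:B}
\leavevmode
\begin{enumerate}
\item Let $D=3$. Condition \textup{(B)} asks for the orders $5m,m,2m$ along $H_1,H_2,H_3$. In weight $a$, orders $\mu_im$ along the $H_i$ cost at most $P\Phi(a;\mu_1,\mu_2,\mu_3)$. The other mirrors cost at most $P'\Phi(a;5,1,2)$, and all of \textup{(B)} costs at most $P\Phi(a;5,1,2)$.
\item Let $D\ne3$. Then \textup{(B)} costs at most $0.97$ in weight $k$, unless $D=4$, $k=15$ and $\det L\le2$. In that case the mirrors outside $H_2$ cost at most $0.004$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $v\in L_p$ be primitive, of norm $m$. The reflection in $v$ with eigenvalue $\zeta$ preserves $L_p$ if and only if $(\zeta-1)(L_p,v)\subset m\OO_p$. We apply \eqref{siegel} to the twists of $L$ by the $h_E$ ideal classes. The degree of a family of mirrors is then at most $h_Eu_k$ times the product of the local factors $\sum|m|_p^{-n}p^{-t_p}\delta_p$, summed over the possible local types.

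Let $p\nmid D$. Then $(L_p,v)$ is $\OO_p$, or $p\OO_p$ with $p\mid d$. Also $m\OO_p=(L_p,v)$, except that $m\OO_p=2(L_p,v)$ is allowed when $\zeta=-1$. In a unimodular lattice of rank $s$, primitive vectors have density $1-(\chi(p)/p)^s$ at a unit. At a nonunit this is multiplied by $1-(\chi(p)/p)^{s-1}$. Both values are at most $\min(\frac32,1+p^{1-s})$. So the two values of $(L_p,v)$ contribute at most $p^{-t_p}+p^{1-k}$ and $\frac32p^{t_p-k}$. The extra type at $p=2$ obeys the same bounds multiplied by $2^n$.

Let $p\mid D$ be odd and $\zeta=-1$. Then $m$ is a unit. Counting points on a quadric in $k-2t_p$ variables bounds the factor by $p^{-t_p}+p^{-7}$. For $D=3$ and $\zeta=\omega$, the line contains a vector of unit norm in $M_3$, and the factor is at most $1.001\cdot3^t$ by \eqref{coset}. This proves (1).

Let $2\mid D$ and $\zeta=-1$. Then $4\nmid m$, and the factor at $2$ is at most $(2^n+1)2^{-t_2}\delta$. By \eqref{coset} we may take $\delta=4.01$ in general, $\delta=2.01$ if $D=4$, and $\delta=1.01$ if moreover $L$ is odd. For $D\ge7$, the bounds $h_E\le D/2$ and $\phi(1/k)\le e-1$ give a cost of at most $0.42$. The largest value occurs for $(D,k)=(8,15)$.

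For $D=4$ and $\zeta=i$, the line contains a vector of unit norm in $M_2$. So the total cost is at most
\[
Pu_k\bigl((2^n+1)2^{-t_2}\delta\,\phi(1/k)+2.02\cdot2^{t_2}\phi(3/k)\bigr).
\]
The lattice $L$ is odd if $k=15$. It is also odd if $k=16$ and $\det L=1$, since no even unimodular $\Z$-lattice has signature $(30,2)$. The two terms are thus at most $0.67$ and $0.26$ for $k=15$ and $\det L\ge3$. They are at most $0.85$ and $0.11$ for $k=16$, and at most $0.78$ and $0.03$ for $k\ge17$. For $k=15$ and $\det L\le2$ the second is at most $0.004$.
\end{proof}

\subsection{Cusp obstructions}
\begin{prop}\label{prop:A}
Condition \textup{(A)} costs at most $0.003$ in weight $k$. For $D=3$ its cost in weight $a$ is at most
\[
Pu_k\bigl(1.001\cdot3^t(c/a)^n+2\sigma(2c/a)^n\bigr).
\]
\end{prop}

\begin{proof}
Order $\mu m$ along $\Delta_i$ costs at most $(\mu/a)^n|\Delta_i^n|/\lambda^n$. Let $s'$ be the width of this cusp for $\Gamma'$. The boundary parameter satisfies $-\log\|q\|^2=2\pi/(s'x(\rho,z))$. By Stokes's theorem, $|\Delta_i^n|$ is $(2\pi/s')^n$ times the volume of the quotient of the horoball $\{x(\rho,z)\le1\}$. So the cost is at most the mean over $z$ of $\sum(2\pi\nu/(as_0))^n$, the sum being over the cusps with $x(\rho,z)\le1$.

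After twisting by an ideal class, let $\rho$ generate $M\cap E\rho$. Let $b$ be the product of the primes $p\mid d$ with $\rho\in pL_p^*$, and let $D_0$ be the squarefree part of $D$. Since $T_{s_0}$ preserves $M$, we have $s_0\ge\sqrt{D_0}/b$. Apply \eqref{siegel} with $m=0$. With the weight $b^n$, the unramified factors obey the same bounds as in Proposition \ref{prop:B}. By \eqref{coset} at the ramified primes, the cost is at most
\[
2.03\,h_Eu_kP\Bigl(\frac{4\pi}{a\sqrt{D_0}}\Bigr)^n\prod_{p\mid D}p^{t_p}.
\]
This is less than $0.003$ for $a=k$ and $D\ne3$. For $D=3$, the factor at $3$ is at most $1.001\cdot3^t$ for all $\rho$. It is at most $3^{-t}+2\cdot3^{-k/2}\le2\sigma$ for those in $L$. This gives the stated bound.
\end{proof}

\subsection{Elliptic obstructions}
\begin{prop}\label{prop:C}
After discarding conditions implied by \textup{(B)}, condition \textup{(C)} costs at most $0.01$ in weight $k$. For $D=3$ its cost in weight $a$ is at most
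\begin{itemize}
\item $0.01$ if $k=15$, $t\le2$ and $a\ge6$;
\item $0.33$ if $k=15$ and $a\ge4$, and $0.01$ if moreover $d=1$;
\item $0.0005$ if $k\in\{16,17\}$, $t\le1$ and $a\ge7$.
\end{itemize}
\end{prop}

\begin{proof}
Only $D=3,4,8$ occur. Let $\pi$ be the ramified prime of $E$, and let $Q$ be the minimal polynomial of $g$ on $W=W_g$. Then $Q(1)\pr_W$ preserves $L$. For the types $\frac16(1,\dots,1)$ and $\frac1{12}(1,5)$, the number $Q(1)$ is a unit and $L_W$ is an orthogonal summand. In the other cases $\pi\pr_W$ preserves $L$. Then $L_W$ is a summand away from $\pi$. At $\pi$ its Jordan components have scale $1$, $\pi$ or $\pi^2$, and the last lies in $\pi L^*$.

\emph{Step 1: discarding planes.} Let $D\in\{3,4\}$ and $r=2$. Suppose that $\det L_W\in\{1,p,p^2\}$, where $p=|\pi|^2$. Hermite's bound gives $(\min L_W)^2\le\frac D2\det L_W$, with equality only for the root lattice $D_4$.

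If $\det L_W=1$, then $L_W=\langle1\rangle^2$ gives two mirrors of order $w$. If $\det L_W=p^2$, then $\pi^{-1}L_W\subset M$ gives two mirrors of order at least $3$. If $\det L_W=p$, there is a vector of norm at most $2$, hence a mirror. For $D=4$ we get either a mirror of order $4$, or $D_4$ with six mirrors. Only $\langle1\rangle^2$ and this $D_4$ can be summands. In all cases (B) implies (C) for $W$, so we discard these planes.

\emph{Step 2: local factors in \eqref{grass}.} Let $p$ be nonsplit, with residue field of size $q$ in $E$. Let $R$ be the radical of the reduction of $L_p$, and suppose that the reduction of $L_W$ meets $R$ in dimension $b$. Put $\alpha=\dim R-b$, $\beta=k-r-\alpha$ and $C_q=\prod_{i\ge1}(1-q^{-i})^{-2}$. Such subspaces have measure at most $C_qq^{-b\beta}$. For a summand we have $|\det L_W|_p^{-1}=q^{b/2}$, so the summands among them contribute at most
\begin{equation}\label{summand}
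C_q\,q^{-(b\beta+(r-b)\alpha)/2}.
\end{equation}

For $p\nmid D$, the part of $\mu_p$ with $L_W$ unimodular is at most
\[
\prod_{i=1}^r\frac{1-(\chi(p)/p)^{k-r+i}}{1-(\chi(p)/p)^i}.
\]
For $p\mid d$ and $b\ge1$, the quantity \eqref{summand} is at most $C_qp^{r-k}$. Hence $\prod_{p\nmid D}\mu_p\le3$. The planes left after Step 1 have $b\ge1$ at some inert prime. For planes one may replace $C_q$ by $16/9$, and $b=2$ gives the power $p^{-k}$. Also $L(1,\chi)\prod_{p\nmid D}(1-p^{-2})^{-1}<0.97$ for $D=3,4$. So for these planes $\prod_{p\nmid D}\mu_p\le2.5\,p_0^{2-k}$, where $p_0$ is the least inert prime. There are no such planes if $d=1$.

At the ramified prime we have $|\det L_W|_p^{-1}\le p^{(r+b)/2}$. So $\mu_2\le48\cdot2^{rk/2}$ for $D=4,8$. For $D=3$ and summands, $b$ is even and $\mu_3\le10$. For the type $\frac13(1,1)$, the number $|\det L_W|_3^{-1}$ equals $9$ only if $b=2$. It equals $3$ only if $b\ge1$ or the reduction of $L_W$ is totally isotropic. Counting pairs of vectors over $\mathbb F_3$ gives
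\[
\mu_3\le\tfrac{27}{16}\bigl(5+1.003\cdot3^{k-3}+3^{2t}\bigr)\le1.7\,(3^{k-3}+3^{2t}).
\]

\emph{Step 3.} We obtain the following bounds for the degrees.
\[
\begin{array}{c|l|l}
D&\text{type}&\text{degree at most}\\\hline
3&\frac13(1,1)&4.25\cdot2^{2-k}(3^{k-3}+3^{2t})B_2\\
3&\frac16(1,1)&25\cdot2^{2-k}B_2\\
3&\frac16(1,\dots,1),\ r=3,4,5&30B_r\\
4&\frac14(1,1),\ \frac1{12}(1,5)&120\cdot3^{2-k}2^kB_2\\
4,\ 8&\frac14(1,1,1),\ \frac18(1,3)&144\cdot2^{rk/2}B_r
\end{array}
\]
With $t\le k/2$, all of them decrease in $k$. Inserting them in \eqref{first} gives the assertions.
\end{proof}

\section{Theta functions}\label{sec:theta}
In this section $D=3$.

\subsection{A positivity property}
Let $\Lambda$ be an integral Hermitian lattice. Fix an orthogonal decomposition of $\Lambda\otimes_\Z\R$ into a positive and a negative part, with majorant $\|\cdot\|$. Reverse the complex structure on the negative part, and take orthonormal coordinates $X_i$. The Hermitian form $H$ with $H(X,X)=\frac2{\sqrt3}\|X\|^2$ and the semicharacter $(-1)^{(v,v)}$ define an ample line bundle on the torus $(\Lambda\otimes\R)/\Lambda$. Its canonical theta functions form a space of dimension $\det\Lambda$ \cite[Chapter 3]{BL}. Up to a positive constant, the reproducing kernel of this space is the Poincar\'e series
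\[
\sum_{v\in\Lambda}(-1)^{(v,v)}\exp\pi\bigl(H(X,X')+H(v,X')-H(X,v)-\tfrac12H(v,v)\bigr).
\]
Taking the coefficient of $X^\alpha\overline{X'}^\alpha$ gives
\begin{equation}\label{pos}
S_\alpha:=\sum_{v\in\Lambda}(-1)^{(v,v)}e^{-c\|v\|^2/2}\prod_i\mathrm L_{\alpha_i}(c|v_i|^2)\ \ge0,
\end{equation}
where $\mathrm L_j$ is the Laguerre polynomial. The inequality is strict exactly when $X^\alpha$ occurs in some theta function. For $y=\frac1{2\sqrt3}\frac{1+s}{1-s}$, the generating function of the $\mathrm L_j$ gives
\begin{equation}\label{gen}
\sum_{v\in\Lambda}(-1)^{(v,v)}e^{-2\pi y\|v\|^2}=(1-s)^{\operatorname{rank}\Lambda}\sum_\alpha S_\alpha s^{|\alpha|}.
\end{equation}
For definite $\Lambda$, this is the expansion of the theta series $\sum q^{(v,v)}$, $q=e^{2\pi i\tau}$, at $\tau_0=\frac12+\frac i{2\sqrt3}$.

Let $g_1=1+6q+6q^3+\cdots$ be the theta series of $\langle1\rangle$, and let $g_6=q\prod_j(1-q^j)^6(1-q^{3j})^6$. They satisfy $g_j(-1/(3\tau))=(\sqrt3\tau/i)^jg_j(\tau)$. Modulo the Fricke group of level $3$, the only zero of $g_1$ is a simple zero at $\tau_0$. The theta series of a definite unimodular lattice lies in $\Z[g_1,g_6]$ \cite[Chapter 7]{CS}.

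\subsection{Proof of Theorem \ref{thm:nef}}
We show that $N_k$ is a positive multiple of the class of a semipositive Taylor coefficient of the Kudla--Millson form at $\tau_0$. This reflects the factorization of that form into holomorphic and antiholomorphic parts, as in \cite{BMM}.

Put $j=k-14\in\{1,2,3\}$. Apply the above to $\Lambda=\I_{n,1}$ and a point $z$, with $X_0$ the coordinate on $z$. There is a single theta function. It is an eigenfunction of $\OO^\times$, with a character independent of $z$ by continuity. At the standard base point it is a product of $k$ functions of one variable, each with a simple zero at the origin by \eqref{gen}. So $S_\alpha\ne0$ implies
\[
\alpha_1+\dots+\alpha_n-\alpha_0\equiv n-1\equiv j\pmod6,
\]
and in particular $|\alpha|\ge j$.

Let $\xi$ be a unit tangent vector at $z$, and let $X_1$ be the corresponding coordinate. For $y=\operatorname{Im}\tau$, the Kudla--Millson form \cite{KM} is the closed $(1,1)$-form with
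\[
\kappa_\tau(\xi)=\sum_{v\in\Lambda}(4\pi y|v_1|^2-1)\,e^{-4\pi y\,x(v,z)}q^{(v,v)} .
\]
Its class in $H^2(Y,\C)$ is the holomorphic series $\mathcal Z(\tau)=-\lambda+6H_1q+6H_2q^2+\cdots$. Poisson summation gives $\mathcal Z(-1/(3\tau))=-(\sqrt3\tau/i)^k\mathcal Z(\tau)$.

For $\tau=\frac12+iy$, differentiating the generating function in the first variable gives
\[
-\kappa_\tau(\xi)=(1-s)^k\sum_\alpha S_\alpha\bigl(\alpha_1s^{|\alpha|-1}-(\alpha_1+1)s^{|\alpha|+1}\bigr).
\]
So $\mathcal Z$ vanishes to order at least $j-1$ at $\tau_0$. The coefficient of $s^{j-1}$ in $-\kappa_\tau$ is the closed form $\beta(\xi)=\sum_{|\alpha|=j}\alpha_1S_\alpha$. It is semipositive by \eqref{pos}.

The differential $\mathcal Z\,g_1^{-j}g_6^{-2}\,d\tau$ is invariant under the Fricke group. Its only poles are at the cusp and at $\tau_0$, and the latter is at most simple. We have
\[
g_1^{-j}g_6^{-2}=q^{-2}+(12-6j)q^{-1}+(90-54j+18j^2)+\cdots,
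\]
so the constant term of $\mathcal Zg_1^{-j}g_6^{-2}$ is $-6N_k$. By the residue theorem, $N_k$ is a multiple of $[\beta]$. The multiple is positive because $\deg N_k>0$ by \eqref{coset}. Lemma \ref{lem:nef} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:eff}}
We may enlarge $M$ to $M_0=\II_{13,1}\oplus\langle d_0\rangle$. Let $\sE$ be the lattice $E_8$, regarded as an $\OO$-lattice of rank $4$ with $\sE=\theta\sE^*$. Its theta series is $E_4(3\tau)$. We use the theta functions of the integral lattice $M_0\otimes\sE$. The model for the construction is Allcock's form of weight $4$ for $\II_{13,1}$ \cite{All}, which he obtained from a Borcherds product.

\emph{Step 1: the definite factor.} The function $E_4$ has a simple zero at $3\tau_0$, and no zero at $3d_0\tau_0$ for $d_0>1$. By \eqref{gen}, some theta function of $\sE$ has nonzero differential at the origin. For $d_0>1$, some theta function of $\langle d_0\rangle\otimes\sE$ is nonzero there.

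The unit $\omega$ acts trivially on $\sE^*/\sE$. So it commutes with the Heisenberg group up to a character of $\sE^*/\sE$. This character is invariant under $-1$ and of odd order, hence trivial. By Schur's lemma $\omega$ acts by a scalar, and the nonzero differential identifies it. Thus
\begin{equation}\label{cubic}
\vartheta(\omega X)=\omega\,\vartheta(X)\quad\text{for every theta function $\vartheta$ of $\sE$.}
\end{equation}

\emph{Step 2: the theta constant of $\II_{13,1}\otimes\sE$ is not identically zero.} It suffices to treat the two summands. For $\II_{1,1}\otimes\sE$, the sum $S_0$ tends to $+\infty$ at a cusp, where the isotropic sublattice dominates.

The complex Leech lattice has automorphism group $6\cdot\mathrm{Suz}$. An element of order $13$ fixes no nonzero vector. So the theta series of its tensor product with $\sE$ has weight $48$ and is congruent to $1$ modulo $13$. Comparing with $E_{12}(\tau)+3^6E_{12}(3\tau)$ shows that
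\[
g_1^{12}-72g_1^6g_6-216g_6^2\equiv1\pmod{13}.
\]
Hence the coefficient of $g_6^8$ in our theta series is congruent to $216^4$. It is nonzero, so the series does not vanish at $\tau_0$.

\emph{Step 3: modular forms.} As $z$ varies, $M_0\otimes\sE$ gives a holomorphic family of polarized abelian varieties. Its Lie algebra is $(V_\C/\lambda)^{\oplus4}\oplus(\lambda^{-1})^{\oplus4}$, so its Hodge bundle is $\lambda^8$. By the theta transformation formula \cite[Chapter 8]{BL}, the theta functions with characteristics span a space $\mathcal T$ of families $\vartheta_z$ with the following properties.
\begin{itemize}
\item They are homogeneous of degree $-4$ in the vector $z$, and $\mathcal T$ specializes isomorphically at each $z$.
\item Their values and differentials at the origin are holomorphic in $z$.
\item $\U(M_0)$ acts on $\mathcal T$ through a finite quotient, by $\vartheta_z(X)\mapsto\vartheta_{gz}(gX)$.
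\end{itemize}

Let $r\in M_0$ have norm $1$, and let $s_r$ be the reflection with eigenvalue $\omega$. At a point $z\in r^\perp$, apply \eqref{cubic} to the sublattice $r\otimes\sE$. It shows that $s_r$ acts on $\mathcal T$ as the scalar $\omega$. So the forms $\vartheta_z(0)$, of weight $4$, vanish on $H_3$. If $d_0>1$, one of them is nonzero by Steps 1 and 2. Then $4\lambda-H_3$ is effective, which suffices.

\emph{Step 4: the case $d_0=1$.} Restrict the differential at the origin to a suitable copy of $V_\C/\lambda$. By Steps 1 and 2 we obtain a nonzero $\Gamma'$-invariant holomorphic $1$-form $\eta=\sum_b\eta_b\,dz_b$ on the cone over $\B^{14}$. Its coefficients have degree $-4$, and $s_r^*\eta=\omega\eta$. Hence
\[
\Psi=\det(\partial\eta_b/\partial z_a)_{0\le a,b\le14}
\]
is a modular form of weight $75$. In orthogonal coordinates with $z_1=(z,r)$, the entries with $a,b\ne1$ are divisible by $z_1$. So $\Psi$ vanishes to order at least $13$ along $H_3$.

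It remains to show that $\Psi\ne0$. The lattice $M_0$ contains $\I_{14,1}$, and we use its coordinates. No $\eta_b$ is identically zero, because $\Gamma'$ acts irreducibly on $V_\C^*$. Let $\prod_az_a^{m_{ab}}$ be the lexicographically first monomial of $\eta_b$ at the base point. The fourteen coordinate reflections give $m_{ab}\equiv1-\delta_{ab}\bmod3$ for $a\ge1$. The same holds for $a=0$, since $\sum_am_{ab}=-4$. Therefore $\det(m_{ab})\equiv14\not\equiv0\bmod3$. The leading coefficient of $\Psi$ is a nonzero multiple of this determinant. \qed

\section{Reflective obstructions for exceptional lattices}\label{sec:special}

\subsection{Intersections of mirrors}
\begin{prop}\label{prop:second}
\leavevmode
\begin{enumerate}
\item Condition \textup{(B)} costs at most $0.97$ in weight $k$ if $D=4$, $k=15$ and $\det L\le2$. The same holds if $D=3$ and $(k,\det L)$ is $(16,5)$, $(17,2)$, $(18,1)$ or $(16,3^7)$.
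\item If $D=3$ and $(k,\det L)=(15,2)$, then $\vol(7\lambda-\frac15H_2-5H_1)\ge0.04\cdot7^{14}$.
\end{enumerate}
\end{prop}

\begin{proof}
On a component $r^\perp$ of $H_2$, keep the vectors whose inner product with $r$ is zero or a unit. By \eqref{coset},
\[
\deg H_2\le1.002\,\frac{2^{k-1}u_k}{\det L},\qquad
\deg(H_2|_{r^\perp})\ge\gamma:=-1+0.998\,\frac{2^{k-2}u_{k-1}}{2\det L}\Bigl(1+w\bigl(\tfrac34\bigr)^{k-2}\Bigr).
\]
We insert these in \eqref{second}.

For $D=4$, we first enlarge $L$ to a unimodular lattice. The complement of $r$ is odd, since otherwise its reduction would give a nondegenerate alternating form in dimension $13$. We find $\deg H_2\le1.35$ and $\gamma\ge0.639$, so $H_2$ costs at most $0.965$. The other mirrors cost at most $0.004$.

For $(16,5)$, $(17,2)$ and $(18,1)$ we find $\deg H_2\le0.854$ and $\gamma\ge-0.15$. So $H_2$ costs at most $0.93$. For $(16,3^7)$ use $F=H_3-H_1$ instead. Here $\deg F\le0.252$, and we may take $\gamma=-0.66$, since $0.998\cdot3^6u_{15}>0.34$. So order $2m$ along $F$ costs at most $0.88$. In these four cases the other mirrors cost at most $0.01$ by Proposition \ref{prop:B}.

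For (2) we have $\deg H_2\le3.891$ and $\gamma\ge3.27$. So $\vol(7\lambda-\frac15H_2)\ge0.111\cdot7^{14}$. On each component of $H_1$, the divisor $H_2$ has degree at least $7.47$, and $7\lambda-\frac15H_2$ has degree at most $5.51$. As $\deg H_1\le2.38\cdot10^{-4}$, subtracting $5H_1$ loses at most $2.38\cdot10^{-4}\cdot10.51^{14}\le0.071\cdot7^{14}$.
\end{proof}

\subsection{The volume of a nef divisor}
\begin{prop}\label{prop:boot}
Let $D=3$. If $(k,\det L)=(17,1)$, then $\vol(17\lambda-H_2-5H_1)\ge0.001\cdot17^{16}$. If $(k,\det L)=(16,2)$, then $\vol(16\lambda-H_2-5H_1)\ge0.004\cdot16^{15}$.
\end{prop}

\begin{proof}
We work with $\I_{16,1}$ and $N=N_{17}$. Each component $S=r^\perp$ of $H_2$ is a ball quotient for the lattice with $(k,\det L)=(16,2)$.

\emph{Step 1: degrees.} We have $\deg H_2\le1.705$ and $\deg H_1\le2.61\cdot10^{-5}$. On $S$ write $N|_S=16\lambda-R+6H_1|_S$, where $R=H_2|_S+\lambda$ is effective. Sort the components $A^\perp$ of $R$ by the primitive binary lattice $A$. The degree of $H_2$ on $A^\perp$ is
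\[
-\tfrac16\#\{v\in A:(v,v)=2\}+\frac{u_{15}}{\det A}\sum_{v\in A^*}\bigl(2-(v,v)\bigr)_+^{14}\,\mathfrak S_v,
\]
and similarly for $H_1$. This gives the following table, where $A_2$ has Gram matrix $\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$.
\[
\begin{array}{c|c|c|c}
A&\text{theta series of }A^*&\text{degree in }R&\deg(N|_{A^\perp})\\\hline
\langle2\rangle^2&1+12q^{1/2}+36q+\cdots&[1.876,\,1.880]&[14.637,\,14.643]\\
A_2&1+18q^{2/3}+12q+\cdots&[0.1504,\,0.1508]&[15.248,\,15.254]\\
\langle1\rangle^2&1+12q+\cdots&<10^{-7}&<7
\end{array}
\]
Likewise $H_1|_S=F_1+2F_2$, where $F_1$ and $F_2$ correspond to $A=\langle2\rangle\oplus\langle1\rangle$ and $A=\langle1\rangle^2$. Their degrees are at most $5.8\cdot10^{-5}$ and $10^{-8}$. The degree of $N$ on their components is less than $7$.

\emph{Step 2: recursions.} Take the extension $\overline N$ of Lemma \ref{lem:nef}, with $\overline N^{15}\Delta_i=0$. Restrict it to $S$, and increase it in the same way to $\overline N_S$. Put
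\[
d_j=\frac{\overline N^j\lambda^{16-j}}{15^j\,\lambda^{16}},\qquad
e_j=\frac{\overline N_S^j\lambda^{15-j}}{15^j\,\lambda^{15}},\qquad
f_j=\frac{\overline N_S^j\,R\,\lambda^{14-j}}{15^j\,\lambda^{15}},
\]
the last two computed on $S$. Let $x=\vol(N|_S)/15^{15}$. It does not depend on $S$, and $e_{15}\le x$.

Expand one factor $N$ in these products. The boundary does not contribute, by our choice of extensions, and $H_1$ contributes nonnegatively. Therefore
\begin{equation}\label{rec}
d_{j+1}\ge d_j-\frac{\deg H_2}{15}\max_Se_j\quad(j\le15),\qquad 16e_j\le15e_{j+1}+f_j\quad(j\le14).
\end{equation}
Mixed intersection numbers of two nef classes are log-concave \cite[1.6]{Laz}. The table gives $15e_1\le13.974$ and $15f_1\ge29.75$. Also $15^2e_2\le16\cdot15e_1-15f_1+0.003$. Hence $e_1\le0.9316$ and $e_2/e_1\le0.9248$, and so
\[
e_0+\dots+e_{10}\le1+0.9316\sum_{i=0}^90.9248^i\le7.72 .
\]
Log-concavity on the components of $R$ gives $f_j\le1.881\cdot0.9762^j+0.1508\cdot1.017^j$. Running the second inequality of \eqref{rec} downwards from $e_{15}\le x$, we get
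\[
e_{14}\le x+0.096,\quad e_{13}\le x+0.188,\quad e_{12}\le x+0.276,\quad e_{11}\le x+0.360 .
\]
The first inequality of \eqref{rec} now yields
\[
d_{11}\ge1-0.1137\cdot7.72\ge0.122,\qquad d_{15}\ge1-0.1137\,(8.64+4x).
\]
Finally $d_{16}\le d_1d_{15}$ and $15(1-d_1)=\deg H_2-6\deg H_1$. So \eqref{rec} for $j=15$ gives $x\ge0.999\,d_{15}$. It follows that $x\ge0.012$.

\emph{Step 3: removing $H_1$.} On $S$, Lemma \ref{lem:vol} gives
\[
\vol\bigl((N-11H_1)|_S\bigr)\ge0.012\cdot15^{15}-5.8\cdot10^{-5}\cdot18^{15}-10^{-8}\cdot29^{15}\ge0.004\cdot16^{15}.
\]
This divisor is $16\lambda-R-5H_1|_S$, which proves the second assertion. For the first, $N$ restricts to $N_{16}$ on each component of $H_1$, so it has degree at most $9$ there. Keeping one term of $(\overline N+2\lambda)^{16}$, we obtain
\[
\vol(N+2\lambda-11H_1)\ge\binom{16}{5}2^5\,15^{11}d_{11}-2.61\cdot10^{-5}\cdot22^{16}\ge0.001\cdot17^{16}.\qedhere
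\]
\end{proof}

\subsection{An upper bound on a mirror}
\begin{prop}\label{prop:last}
Let $D=3$ and $(k,\det L)=(16,2\cdot3^8)$. Then \textup{(B)} costs at most $0.981$ in weight $16$.
\end{prop}

\begin{proof}
Here $H_1=H_2=0$ and $\deg H_3\le0.3764$. The other mirrors cost less than $0.001$. Each component of $H_3$ is a ball quotient for $M_1=\II_{13,1}\oplus\langle2\rangle$. On it $H_3$ restricts to at least $H'-\lambda$, where $H'$ is defined by the vectors of norm $1$ in $M_1$. We claim that
\begin{equation}\label{claim}
\vol\bigl((16+s)\lambda-sH'\bigr)\le1.109\,(16+s/4)^{14}\qquad(0\le s\le2).
\end{equation}
Granting this, \eqref{slice} bounds the cost of $H_3$ by $1.109\cdot0.3764\cdot4\,\bigl((33/32)^{15}-1\bigr)<0.98$.

We prove \eqref{claim} by slicing twice. We have $M_1^\vee/M_1\cong\OO/2\theta$, and the vectors of norm $7/6$ in $M_1^\vee$ lie in the six unit classes. Let $G$ be the reduced divisor defined by the primitive ones. Then
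\[
\deg G\le1.001\cdot6\cdot\tfrac12\,3^7u_{15}\,(7/6)^{14}\le26.94 .
\]
For such a vector $v$, the lattice $v^\perp\cap M_1$ has determinant $7\cdot3^{-7}$. Fix $y\in\OO$ with $|y|^2=7$. Let $G'$ be the divisor on $v^\perp$ defined by the $v'\in M_1^\vee$ of norm $7/6$ with $(v',v)=y/6$ and $A=\OO v+\OO v'$ primitive. The projection $r=v'-yv/7$ has norm $1$, so $\deg G'\le1.001\cdot6\cdot3^7u_{14}/7\le3.433$.

We now compute degrees on a component $A^\perp$ of $G'$. Its lattice has determinant $21\cdot3^{-7}$. Put $K=0.999\cdot3^7u_{13}/21>0.68195$ and $[j]=(j/21)^{12}$. The only nonzero vectors of norm at most $7/6$ in $A$ are the unit multiples of $v$ and $v'$. So $A^\perp$ lies in no hyperplane of $H'$, in at most two of $G$, and in one of $G'$.

For $X\in M_1$ we have $(X,v)=a/\theta$ and $(X,r)=e/(y\theta)$, where $(a,e)$ runs over all pairs in $\OO^2$ with $e\equiv-a\bmod y$. If $X$ has norm $1$, its projection to $A^\perp$ has norm $(21-6|a|^2-|e|^2)/21$. Hence
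\[
\deg(H'|_{A^\perp})\ge K\bigl([21]+12[14]+6[12]+6[11]\bigr)>0.75 .
\]
If $X\in M_1^\vee$ has norm $7/6$, then $(X,v)=b/6$ with $b$ prime to $6$, and $X-bv\in M_1$. So $(X,r)=e/(y\theta)$ with $e\equiv\theta b\bmod y$. The projection has norm $(\frac12(49-|b|^2)-|e|^2)/21$. The units represent the nonzero classes modulo $y$, and the terms with $|b|^2=1,7,13,19$ give
\[
\deg(G|_{A^\perp})\ge-2+K\bigl(6[23]+12[21]+12[20]+6[18]+24[17]+18[15]+66[14]\bigr)>25.43 .
\]
The terms with $b=y$ give
\[
\deg(G'|_{A^\perp})\ge-1+6K\bigl([21]+6[14]\bigr)>3.28 .
\]
Apply \eqref{slice} to $G$ with $\mu\to\infty$. On each component of $G$, bound the integrand by \eqref{second} for $G'$, again with $\mu\to\infty$. The left side of \eqref{claim} is then at most
\[
\frac{26.94}{25.43}\cdot\frac{3.433}{3.28}\,(16+s-0.75s)^{14},
\]
which proves the claim.
\end{proof}

\section{Completion of the proof of the main theorems}\label{sec:end}

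\begin{proof}[Proof of Theorem \ref{main2}]
A non-cocompact arithmetic lattice in $\mathrm{PU}(1,n)$ is commensurable with some $\Gamma_L$. It lies in the rational points $\GU(V)/E^\times$ of the adjoint group \cite{Bor}. By Theorem \ref{thm:criterion}, it suffices to verify \eqref{goal} for every reduced $L$ with $k\ge15$.

In weight $k$, conditions (A) and (C) together cost at most $0.013$. So Propositions \ref{prop:B} and \ref{prop:second} settle all $D\ne3$. For $D=3$ we have
\[
\Phi(k;5,1,2)\le
\begin{cases}
11.43\,\sigma+0.00227\cdot3^t&(k=15),\\
5.58\,\sigma+0.00056\cdot3^t&(k=16),\\
2.55\,\sigma+0.00013\cdot3^t&(k=17),\\
1.10\,\sigma+0.00003\cdot3^t&(k=18),\\
0.76&(k\ge19).
\end{cases}
\]
The last line uses $\phi(\mu/k)\le e^\mu-1$ and $t\le k/2$. The primes dividing $d$ are congruent to $2$ modulo $3$. The pair $(k,\det L)=(16,3^8)$ does not occur, since it would give an even unimodular $\Z$-lattice of signature $(30,2)$. Hence (B) costs at most $0.97$, except in the following cases:
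\begin{itemize}
\item $k=15$, and either $\det L\le11$, or $t\ge6$ and $d\le5$;
\item $k=16$ and $\det L\in\{1,2,3,4,5,3^7,2\cdot3^8\}$;
\item $k=17$ and $\det L\le2$;
\item $k=18$ and $\det L=1$.
\end{itemize}

Propositions \ref{prop:second}(1) and \ref{prop:last} settle $(16,5)$, $(16,3^7)$, $(16,2\cdot3^8)$, $(17,2)$ and $(18,1)$. For $(16,2)$ and $(17,1)$, the conditions not covered by Proposition \ref{prop:boot} cost less than $0.0009$ by Section \ref{sec:cost}. So these two cases are settled as well.

For the remaining lattices we use a pseudo-effective divisor. If $d_0=1$, then $L\subset\I_{n,1}$, and Theorem \ref{thm:nef} applies directly. If $k=15$ and $d_0\in\{2,5,10,11\}$, then $L\subset\I_{13,1}\oplus\langle d_0\rangle\subset\I_{15,1}$. At most one hyperplane of $H_2$ contains this sub-ball. So restricting $N_{16}$ shows that $10\lambda-H_2$ is pseudo-effective for $L$. For $t\ge6$ we use Theorem \ref{thm:eff}.

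The table lists our choices and the remaining orders along $H_1,H_2,H_3$. Its last column bounds the sum of $P\Phi(a;\mu_1,\mu_2,\mu_3)$, $P'\Phi(a;5,1,2)$ and the costs in Propositions \ref{prop:A} and \ref{prop:C}.
\[
\begin{array}{c|c|c|c|c|c}
k&L&\text{pseudo-effective divisor}&a&(\mu_1,\mu_2,\mu_3)&\text{total cost}\\\hline
15&\det L=1,3,4&9\lambda-H_2-5H_1&6&(0,0,2)&0.13\\
15&5\le\det L\le11&0.85\,(10\lambda-H_2)&6.5&(5,0.15,2)&0.92\\
15&t\ge6,\ d\le5&11\lambda-1.9H_3&4&(5,1,0.1)&0.91\\
16&\det L=1,3,4&9\lambda-H_2&7&(5,0,2)&0.39
\end{array}
\]

Only $(k,\det L)=(15,2)$ is left, and there $H_3=H_1$. We use $0.8\,(10\lambda-H_2)$ and $a=7$. By Proposition \ref{prop:second}(2), $H_1$ and $H_2$ together cost at most $0.96$. The other conditions cost at most $0.02$. Thus \eqref{goal} holds in every case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is a special case of Theorem \ref{main2}. For (2), let $L=\I_{13,1}$. The canonical divisor of $\F_L$ pulls back to $14\lambda-H_2-5H_1$ on $Y$. By \eqref{coset}, $\deg H_2\ge0.998\cdot14.98>14$. General complete intersection curves of a large multiple of $\lambda$ avoid the cusps and the singularities of the Baily--Borel compactification. They sweep out a dense open set and have negative canonical degree. By the criterion of Miyaoka and Mori \cite{MM}, $\F_L$ is uniruled.
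\end{proof}

\end{document}
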